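\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\large\textbf{A Breuer-Major theorem for the number of nodal domains}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
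\end{center}

{\small\noindent\textbf{Abstract:}
Let $N_n$ be the number of nodal domains of a Gaussian spherical harmonic of degree $n$ on $\mathbb{S}^d$. Its chaotic expansion has no term of order one, two or three, and the fourth power of the rescaled covariance is integrable exactly when $d\ge3$. The Breuer-Major theorem therefore suggests Gaussian fluctuations in these dimensions. It does not apply, because $N_n$ is not a local functional.

We prove that $N_n$ satisfies a central limit theorem in every dimension $d\geq3$, with a polynomial rate in the Wasserstein distance. We also prove that $\Var N_n\ge n^{d-o(1)}$. The proofs combine Malliavin calculus with algorithms that explore one nodal domain at a time, and with an interpolation theorem for spherical harmonics at the almost singular points of a random one.
}

\section{Introduction and statement of the main results}

Let $Y$ be a centered stationary Gaussian field with unit variance and covariance $\rho$, and let $f$ be a square-integrable function of Hermite rank $q$. By the Breuer-Major theorem \cite{BM}, if $|\rho|^q$ is integrable, then the integral of $f(Y)$ over a large region has Gaussian fluctuations on the scale of the square root of the volume. Campese, Nourdin and Nualart \cite{CNN} used Malliavin calculus to obtain a functional version for processes and to relax stationarity. Their motivation was the length of a random curve and, beyond it, the more complicated functionals that arise in geometry.

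The tightness question studied in \cite{CNN,NN} has now been settled under a finite variance assumption \cite{MPZ,MZ,BH}. The geometric question is well understood for \emph{local} functionals, even when the field is a strongly correlated random eigenfunction; see for instance \cite{MR,NPR,MRW,Gr}. This paper deals with the basic \emph{non-local} functional of such a field, the number of its nodal domains.

Let $M$ be the sphere of radius $n$ in $\R^{d+1}$, and let $\HH$ be the space of real spherical harmonics of degree $n$ on $M$. We equip $\HH$ with the multiple of the $L^2$ scalar product for which a standard Gaussian vector $F$ of $\HH$ satisfies $\E[F(x)^2]=1$. For a continuous function $f$ on $M$, let $N(f)$ be the number of its nodal domains, that is, of connected components of $\{f\ne0\}$. Set
\[
N_n=N(F),\qquad \sigma_n^2=\Var N_n .
\]
Almost surely, the zero set of $F$ has $N_n-1$ components. Nazarov and Sodin \cite{NS09,NS16} proved that $N_n/n^d$ converges in mean to a positive constant.

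What should the fluctuations be? Since $N(-F)=N(F)$, the odd chaotic components of $N_n$ vanish. By rotation invariance, the second one is a multiple of $\|F\|^2-\dim\HH$. It vanishes too, because $N(F)$ is independent of $\|F\|$. Thus $N_n$ has Hermite rank at least four. The covariance of $F$ decays like the distance to the power $-(d-1)/2$, so the Breuer-Major condition with $q=4$ holds if and only if $d\ge3$. Our main result is a central limit theorem in this whole range. We write $d_{W}$ for the quadratic Wasserstein distance.

\begin{theorem}\label{thm1}
Let $d\ge3$. For all sufficiently large $n$,
\[
d_{W}\left(\frac{N_n-\E[N_n]}{\sigma_n},\,\mathcal N(0,1)\right)\le n^{-1/23}.
\]
In particular, $(N_n-\E[N_n])/\sigma_n$ converges in law to a standard Gaussian variable.
\end{theorem}

The proof requires a lower bound on the variance, and we obtain one with the exponent suggested by the Breuer-Major theorem.

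\begin{theorem}\label{thm2}
Let $d\geq3$ and $\beta>0$. Then $\sigma_n^2\ge n^{d-\beta}$ for all sufficiently large $n$.
\end{theorem}

Let us compare these statements with earlier work. For $d=2$, the percolation heuristics of Bogomolny and Schmit \cite{BS} predict a variance of order $n^{2}$, and Nazarov and Sodin \cite{NS20} proved by a planar argument that it exceeds a small positive power of $n$. Beliaev, McAuley and Muirhead obtained lower bounds for planar waves at non-zero levels \cite{BMM22}. They also proved a central limit theorem for component counts of a class of fields whose correlations decay faster than $|x|^{-9d}$ \cite{BMM24}. Further limit theorems for non-local functionals are in \cite{Mc}, and in \cite{MM} for the Gaussian free field. For Euclidean monochromatic waves in a box of side $R$, the variance is $O(R^{(3d+1)/2})$ by \cite{BMM23}, where the validity of a central limit theorem is left open. To our knowledge, neither a limit law nor a lower bound tending to infinity for the variance has appeared in the literature for $N_n$ when $d\ge3$. We do not treat $d=2$, and we do not prove an upper bound matching Theorem \ref{thm2}.

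The difficulty is that about $n^d$ domains are governed by about $n^{d-1}$ Gaussian variables, so that the field cannot be resampled locally. Moreover, we use no information on the size of large domains. As in \cite{NS20}, we write the field as $F_0+\e G$. Given $F_0$, the topology depends only on $G$ near the almost singular zeros of $F_0$. The number of domains is the integral of the inverse volume of the domain containing a point, and this domain can be found by an exploration. A large domain takes long to explore but has a small weight; this balance goes back to Aizenman, Kesten and Newman \cite{AKN}.

We need three estimates on what an exploration can learn about a strongly correlated field. The first (Proposition \ref{interp}) says that all not too large sets of almost singular points carry nearly independent data. Its proof uses Maurey's empirical method, as in the work of Rudelson and Vershynin \cite{RV} on restricted isometries. The second (Lemma \ref{inv}) concerns the vector field $-DL^{-1}W$, also central in \cite{CNN}, when $W$ is rotation invariant. It adapts the revealment inequality of Schramm and Steif \cite{SS} and the resampling device of \cite{OSSS}, and it is what allows us to reach $d=3$. The third (Lemma \ref{osc}) provides the test variables for Theorem \ref{thm2}.

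Section \ref{sec2} sets up these tools. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec3} and \ref{sec4}, the latter being independent of the former. The more technical proofs are collected in Section \ref{sec5}.

From now on $d\geq3$, $n$ is large, and $c,C$ are positive constants depending only on $d$, unless stated otherwise. We fix an arbitrarily small $\kappa>0$ and put
\[
w=n^{\kappa},\qquad \ell=\lceil\log^2n\rceil,\qquad \nu=e^{-\ell}.
\]
The notation $A\lesssim B$ means $A\le w^CB$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$, uniformly in the other variables. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. In that case, w.o.p.\ the conditional probability of the complement given any $\sigma$-field is negligible too. By the Cauchy-Schwarz inequality, such complements may be discarded in expectations of variables with polynomially bounded second moments. We do so without comment.

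\section{Preliminaries}\label{sec2}

\subsection{Spherical harmonics}

We have $\dim\HH\asymp n^{d-1}$ and $\int_Mh^2\asymp n\|h\|^2$ for $h\in\HH$. By Courant's theorem, $N(h)\le Cn^d$. Let $K_x\in\HH$ be the unit vector such that $h(x)=\ip{h}{K_x}$. Interior elliptic estimates give $\|h\|_{C^k}\le C_k\|h\|$. Geodesic balls are denoted by $B(x,r)$. Since $h(-x)=(-1)^nh(x)$, we also use the geodesic distance $\varrho(x,y)$ from $x$ to $\{y,-y\}$.

The classical estimates for Gegenbauer polynomials \cite[Theorems 7.32.2 and 8.1.1]{Sz} give
\begin{equation}\label{decay}
|\ip{K_x}{K_y}|\le C(1+\varrho(x,y))^{-(d-1)/2}.
\end{equation}
They also show that, in normal coordinates, $F$ converges in law, locally in every $C^k$, to the Euclidean wave. This is the stationary field on $\R^d$ whose spectral measure is uniform on $\mathbb S^{d-1}$.

The values and gradients of the Euclidean wave at distinct points form a non-degenerate vector. Indeed, a linear relation gives a finitely supported distribution $T$ of order at most one with $\widehat T=0$ on $\mathbb S^{d-1}$. By Rellich's theorem, the outgoing solution of $(\Delta+1)u=T$ then has finite support, which forces $T=0$. Together with (\ref{decay}) and interior estimates, this shows that $(F(x),\nabla F(x),F(y),\nabla F(y))$ has a density bounded by $C_a$ whenever $\varrho(x,y)\ge a>0$.

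By Gaussian concentration, $\|F\|_{C^2}\le\log n$ w.o.p. On this event, if $|F|+|\nabla F|\le\beta\le1$ at a point, then $|F|+|\nabla F|\le C\beta$ on the ball of radius $\beta/\log n$ around it. Comparing with the expected volume of the set where the latter inequality holds, we get
\begin{equation}\label{stable}
\PP\big(\min_M(|F|+|\nabla F|)\le\beta,\ \|F\|_{C^2}\le\log n\big)\lesssim \beta n^d .
\end{equation}

Let $V_{x,L}$ be the orthogonal complement in $\HH$ of the functions whose derivatives of order at most $L$ vanish at $x$. Let $\Pi_{x,L}$ be the projection on it. Note that $V_{-x,L}=V_{x,L}$ and $\dim V_{x,L}\le(L+1)^d$. The next lemma is proved in Section \ref{sec5}.

\begin{lemma}\label{jets}
{\rm(a)} If $L'-L\ge e^2\varrho(x,y)$, then $\|\Pi_{y,L}(I-\Pi_{x,L'})\|\le e^{-(L'-L)}$.

\noindent{\rm(b)} If $1\le L\le n^{1/3}$, then $\|\Pi_{x,L}h\|^2\le C\int_{B(x,2L^2)}h^2$ for all $h\in\HH$, and
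\[
\|\Pi_{x,L}\Pi_{y,L}\|\le CL^{2d}(1+\varrho(x,y))^{-(d-1)/2}.
\]
\end{lemma}

\subsection{Explorations of a Gaussian vector}

Let $X$ be a standard Gaussian vector of a Euclidean space, and fix a finite list of subspaces. An \emph{exploration} queries subspaces from the list one at a time and observes the projection of $X$ on each. It uses only its past observations to choose the next subspace or to stop. We write $\cF$ for the $\sigma$-field of the observations, and $P$ for the projection on the sum of the queried subspaces.

By induction on the number of steps, $P$ and $PX$ are $\cF$-measurable and, given $\cF$, the vector $(I-P)X$ is centered Gaussian with covariance $I-P$. Hence, for a fixed vector $h$,
\begin{equation}\label{ibp}
\E[\ip Xh\,|\,\cF]=\ip{PX}h,\qquad \E[\ip Xh^2-\|h\|^2\,|\,\cF]=\ip{PX}h^2-\|Ph\|^2 .
\end{equation}
The same induction shows that $\exp(\theta\ip{PX}h-\theta^2\|Ph\|^2/2)$ has mean one for all $\theta\in\R$. Thus $\PP(|\ip{PX}h|\ge a,\ \|Ph\|\le b)\le2e^{-a^2/2b^2}$. A union bound over dyadic values of $b$ gives
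\begin{equation}\label{selfn}
|\ip{PX}h|\le\ell\,(\|Ph\|+\nu\|h\|)\quad\mbox{w.o.p.}
\end{equation}
We refer to \cite{NP} for the Malliavin derivative $D$ and the multiple integrals $I_q$.

\begin{lemma}\label{inv}
Let $X$ be a standard Gaussian vector of $\HH$. Let $W$ be a rotation invariant element of its $q$th chaos, $q\ge1$, and put $k(X)=DW/q$. For every exploration of $X$ with $\operatorname{rank}P\le r$,
\[
\E\|Pk(X)\|^2\le\frac{4r}{\dim\HH}\,\E[W^2].
\]
\end{lemma}

\begin{proof}
Put $\theta=r/\dim\HH$. Write $W=I_q(f)$, so that $k=I_{q-1}(f)$ and $\E\|k\|^2=\E[W^2]/q$. Let $X^*$ be an independent copy of $X$. Then $X'=PX^*+(I-P)X$ is standard Gaussian and independent of $\cF$. The rotation group acts irreducibly on $\HH$ and $f$ is invariant. By Schur's lemma, $\E\|Pk(X')\|^2\le\theta\,\E\|k\|^2$ and $\|P^{(i)}f\|^2\le\theta\|f\|^2$, where $P^{(i)}$ acts on the $i$th tensor factor.

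Let $f_P=((I-P)^{\otimes(q-1)}\otimes I)f$. Then $\E[k(X')|X]=I_{q-1}(f_P)$. Given $\cF$, this is also the component of order $q-1$ of $k(X)$, seen as a polynomial in $(I-P)X$. Since $I-(I-P)^{\otimes(q-1)}\le\sum_{i<q}P^{(i)}$, we obtain
\[
\E\ip{k(X)}{k(X')}=(q-1)!\,\E\|f_P\|^2\ge(1-(q-1)\theta)\,\E\|k\|^2 .
\]
Thus $\E\|k(X)-k(X')\|^2\le2(q-1)\theta\,\E\|k\|^2$, and $\E\|Pk(X)\|^2\le(4q-2)\theta\,\E\|k\|^2$.
\end{proof}

\begin{lemma}\label{osc}
Let $X$ be a standard Gaussian vector of a space containing $\HH$. Let $\mathcal I\subset M$ satisfy $|\ip{K_x}{K_y}|\le1/8$ for distinct $x,y\in\mathcal I$, and put $\Gamma=\sum_{x\in\mathcal I}e^{i\ell(\ip X{K_x}-\theta_x)}$ with $\theta_x\in\R$. For an exploration of $X$, let $\Lambda=\{x\in\mathcal I:\|PK_x\|\ge1/4\}$. Then, up to negligible errors,
\[
\E[\Gamma]=0,\qquad\E|\Gamma|^2=|\mathcal I|,\qquad \E\big|\E[\Gamma|\cF]\big|^2\le\E|\Lambda| .
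\]
Moreover, $|\Lambda|\le C(\operatorname{rank}P)^{3/2}$.
\end{lemma}

\begin{proof}
The set $\mathcal I$ is $c$-separated for $\varrho$, so $|\mathcal I|\le Cn^d$. The first two claims follow from the formula for the Gaussian characteristic function. Let $g_x$ be the terms of $\Gamma$, and $\Gamma_\Lambda=\sum_{x\in\Lambda}g_x$. If $x\notin\Lambda$ and $y\neq x$, then $\|(I-P)K_x\|\ge1/2$ and
\[
\|(I-P)(K_x-K_y)\|\ge\ip{K_x-K_y}{(I-P)K_x}\ge1-\tfrac1{16}-\tfrac18-\tfrac14\ge\tfrac12 .
\]
So $\E[g_x|\cF]$ and $\E[g_x\overline{g_y}|\cF]$ have modulus at most $e^{-\ell^2/8}$. Up to negligible errors, we deduce that $\E[\Gamma|\cF]=\E[\Gamma_\Lambda|\cF]$ and $\E|\Gamma_\Lambda|^2=\E|\Gamma|^2-\E|\mathcal I\setminus\Lambda|=\E|\Lambda|$. This gives the third claim. Finally, by (\ref{decay}),
\[
\frac{|\Lambda|^2}{16^2}\le\Big(\tr P\sum_{x\in\Lambda}K_x\otimes K_x\Big)^2\le\operatorname{rank}P\sum_{x,y\in\Lambda}\ip{K_x}{K_y}^2\le C\operatorname{rank}P\;|\Lambda|^{1+1/d},
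\]
and $d/(d-1)\le3/2$.
\end{proof}

\subsection{Unstable cells}

Let $(x_j)$ be a maximal $a_0$-separated subset of $M$, where $a_0>0$ is a small constant depending only on $d$. The closed balls $Q_j$ of center $x_j$ and radius $2a_0$ are called \emph{cells}. We assume that $K_{x_j}\ge1/2$ on $Q_j$; one more smallness condition on $a_0$ appears in Section \ref{sec4}. Let $(\chi_j)$ be a smooth partition of unity with uniformly bounded derivatives, $\chi_j$ being supported in $Q_j$. For $h\in\HH$, put
\[
V_j=V_{x_j,\ell},\quad\Pi_j=\Pi_{x_j,\ell},\quad\hat h=\sum_j\chi_j\Pi_jh,\quad\|h\|_j^2=\int_{B(x_j,2w)}h^2,
\]
and $s_j(h)=\min_{Q_j}(|\Pi_jh|+|\nabla\Pi_jh|)$.

Let $n^{-3d}\le\e\le w^{-2d}$ and $\delta=\e\ell$. Let $F_0$, $G$ and the $Z_j$ be independent standard Gaussian vectors of $\HH$, $\HH$ and $V_j$, respectively. From now on
\[
F=F_0+\e G .
\]
Since $N$ is scale invariant, $N(F)$ still has the law of $N_n$. We write $\E_0$ for the conditional expectation given $F_0$. The \emph{unstable} cells are those indexed by $J$, where
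\[
J=\{j:s_j(F_0)\le\delta\}\ \subset\ J^*=\{j:s_j(F_0)\le2\delta\}.
\]
Put $G_j=\Pi_jG+\nu Z_j$. Observing $G_j$ amounts to querying a subspace for the standard Gaussian vector $\bG=(G,(Z_j))$ of $\HH\oplus\bigoplus_jV_j$. For a set $S$ of indices, let $P_S$ be the projection on the sum of the corresponding subspaces, and let
\[
\tF_S=\hat F_0+\e\sum_{j\in S}\chi_jG_j .
\]
The following three propositions are proved in Section \ref{sec5}.

\begin{proposition}\label{samp}
W.o.p., $|J^*|\lesssim1+\e n^d$ and $\sum_{j\in J^*}\|h\|_j^2\lesssim(1+\e n)\|h\|^2$ for all $h\in\HH$.
\end{proposition}

\begin{proposition}\label{interp}
W.o.p., for all $S\subset J$ with $|S|\le\e^{1-d}w^{-2d}$ and all $h\in\HH$,
\[
\|P_Sh\|^2\le w^2\sum_{j\in S}\|h\|_j^2+\nu\|h\|^2 .
\]
\end{proposition}

\begin{proposition}\label{top}
The following properties hold w.o.p.
\begin{enumerate}
\item[(a)] $\|\tF_S-F_0\|_{C^2}\le C\e\log n$ for all $S$. At every point that belongs only to unstable cells, $\tF_J-F$ and its gradient are bounded by $e^{-\ell/2}$.
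\item[(b)] There is a homeomorphism of $M$, equal to the identity on $\{|F_0|\ge\delta/2\}$, that maps the nodal domains of $F$ onto those of $\tF_J$.
\item[(c)] For every $x$ with $\tF_J(x)\ne0$, the component of $x$ in $\{\tF_J\ne0\}\cap B(x,w/2)$ contains a ball of radius $w^{-2}$ on which $|F_0|\ge3\delta$.
\end{enumerate}
\end{proposition}

Let $J'\subset J$ be determined by $F_0$. For a nodal domain $\cD$ of $\tF_{J'}$, let $|\cD|$ be the number of cells it meets, and let $S(\cD)=\{j\in J':Q_j\cap\cD\ne\emptyset\}$. Given $F_0$, the domain $\cD_y$ containing a point $y$ is found by the following exploration of $\bG$.

First query $G_j$ for all $j\in J'$ with $y\in Q_j$, and stop if $\tF_{J'}(y)=0$. At each stage, $\tF_{J'}$ is known on the complement $\Omega$ of the interiors of the unqueried cells of $J'$. As long as the path component of $y$ in $\Omega\cap\{\tF_{J'}\ne0\}$ meets such a cell, query the first one it meets. A path starting from $y$ stays in $\Omega$ until its first visit to an unqueried cell of $J'$. Hence the exploration determines $\cD_y$ and queries exactly the cells of $S(\cD_y)$.

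We also need a Lipschitz substitute for $|S(\cD)|$. Let $\psi(t)=\min(1,(t-1)_+)$. For $g\in\HH$, let $\mu_g$ be the measure on $M$ with density
\begin{equation}\label{mu}
\omega_g(y)=w^{2d+1}\,\psi\big(|\hat g(y)|/\delta\big)\sum_{j}\mathbf 1_{B(x_j,w)}(y)\big(1-\psi(s_j(g)/\delta)\big),
\end{equation}
and write $\mu=\mu_{F_0}$. By Proposition \ref{samp}, $\mu(M)\lesssim1+\e n^d$ w.o.p. By Lemma \ref{jets}(a), $\hat F_0-F_0$ is w.o.p.\ uniformly negligible. Proposition \ref{top}(c) then shows that, w.o.p., the nodal domains of $\tF_J$ satisfy
\begin{equation}\label{thick}
\mu(\cD)\ge|S(\cD)|,\qquad\vol\cD\ge w^{-4d}|\cD|,\qquad\#\{\cD:\cD\cap Q_j\ne\emptyset\}\lesssim1\ \mbox{ for all }j .
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We approximate $N_n$ by the terminal value of a Brownian martingale whose bracket is almost deterministic. In this section
\[
\eta=n^{-6/11},\qquad m=\eta^{1-d}w^{-2d},\qquad\mbox{so that}\quad\eta\sqrt n=n^{-1/22}.
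\]

\subsection{The truncated count}

Let $n^{-3d}\le\e\le\eta$ and $J'=J$. Define
\[
\Psi(f,g)=\sum_{\cD}\big(1-\mu_g(\cD)/m\big)_+,
\]
where $\cD$ runs over the nodal domains of $f$. Then, w.o.p.,
\begin{equation}\label{trunc}
0\le N(F)-\Psi(F,F_0)\le\mu(M)/m\lesssim(\eta n)^d\le n^{d/2-1/22}.
\end{equation}
For $y\in M$, let $P_y$ be the projection of the exploration of $\cD_y$, and put
\[
Y_y=\frac{(1-\mu(\cD_y)/m)_+}{\vol\cD_y}\,\mathbf 1_{\{\vol\cD_y\ge w^{-4d}|\cD_y|\}},
\]
with $Y_y=0$ if $\tF_J(y)=0$. Given $F_0$, this variable is determined by the exploration, and $0\le Y_y\le w^{4d}/|\cD_y|$. By Proposition \ref{top}(b) and (\ref{thick}), w.o.p.,
\begin{equation}\label{rep}
\Psi(F,F_0)=\Psi(\tF_J,F_0)=\int_MY_y\,dy .
\end{equation}
By (\ref{thick}) again, only domains with $|S(\cD)|\le m$ contribute, and each cell meets $\lesssim1$ of them. Propositions \ref{interp} and \ref{samp} therefore give, w.o.p.\ and for all $h\in\HH$,
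\begin{equation}\label{key}
\int_MY_y\mathbf 1_{\{P_y\ne0\}}\,dy\lesssim\eta n^d,\qquad\int_MY_y\|P_yh\|^2\,dy\lesssim\eta n\,\|h\|^2 .
\end{equation}

\begin{lemma}\label{deriv}
W.o.p., $\|\E_0[N(F)G]\|\lesssim n^{d/2-1/22}$ and $\|\E_0[\Psi(F,F_0)(G\otimes G-I)]\|_{\rm op}\lesssim\eta n$.
\end{lemma}

\begin{proof}
Let $\|h\|=1$. By (\ref{rep}) and (\ref{ibp}), up to errors that are w.o.p.\ negligible uniformly in $h$,
\begin{align*}
\E_0[\Psi(F,F_0)\ip Gh]&=\E_0\int_MY_y\ip{P_y\bG}h\,dy,\\
\E_0[\Psi(F,F_0)(\ip Gh^2-1)]&=\E_0\int_MY_y\big(\ip{P_y\bG}h^2-\|P_yh\|^2\big)\,dy .
\end{align*}
Apply (\ref{selfn}) conditionally on $F_0$, and then (\ref{key}). The second line is $\lesssim\eta n$ in absolute value. By the Cauchy-Schwarz inequality, the first is $\lesssim(\eta n^d\cdot\eta n)^{1/2}=n^{d/2-1/22}$. Finally, (\ref{trunc}) allows us to replace $\Psi$ by $N$ in the first line.
\end{proof}

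\subsection{Reduction to a martingale}

Let $B$ be a standard Brownian motion in $\HH$ and $T=1+\eta^2$. Then $N(B_T)$ has the law of $N_n$. For $1\le s<T$, the martingale $\E[N(B_T)|B_s]$ has It\^o integrand $(T-s)^{-1/2}\E_0[N(F)G]$, where $F_0=B_s/\sqrt s$ and $\e^2=(T-s)/s$. We use Lemma \ref{deriv} up to the time at which $\e=n^{-3d}$; the integral of $(T-s)^{-1}$ over this range is $O(\log n)$. For $\e=n^{-3d}$, estimate (\ref{stable}) shows that, outside an event of probability $\lesssim n^{-2d}$, no function on the segment from $F_0$ to $F$ has a singular zero. Then $N(F)=N(F_0)$, so the remaining variance is $\lesssim1$. Thus
\begin{equation}\label{noise}
\big\|N(B_T)-\E[N(B_T)|B_1]\big\|_{L^2}\lesssim n^{d/2-1/22}.
\end{equation}

In the rest of the section, $\e=\eta$ and $F_0=B_1$. Define
\[
\Phi(g)=\E[\Psi(g+\eta G,g)],\qquad U(g)=\eta^{-1}\E[\Psi(g+\eta G,g)\,G].
\]
For every $f$ we have $|\Psi(f,g')-\Psi(f,g)|\le\|\omega_{g'}-\omega_g\|_{L^1}/m$. Hence $\Phi$ and $U$ are Lipschitz with constants at most $n^C$, and $\|U\|\le n^{d+1}$.

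When $h$ is small enough, only the indices in $J^*$ contribute to $\omega_{F_0+h}$. By (\ref{mu}), Lemma \ref{jets}(b) and Proposition \ref{samp}, we then have w.o.p.
\[
\frac1m\|\omega_{F_0+h}-\omega_{F_0}\|_{L^1}\lesssim\frac1{m\eta}\sum_{j\in J^*}\|h\|_j\lesssim\eta^{d-1}n^{(d+1)/2}\|h\|\le n\|h\| .
\]
This controls the dependence of $\Phi$ and $U$ on the second argument of $\Psi$. In the first argument we differentiate the Gaussian density and use Lemma \ref{deriv}. The result is that, w.o.p.,
\begin{equation}\label{hess}
\|\nabla\Phi(F_0)-U(F_0)\|\lesssim n,\qquad\|\nabla U(F_0)\|_{\rm op}\lesssim n/\eta .
\end{equation}

The cells break the rotation invariance, and we restore it by averaging over the Haar measure. For $0<t<1$, put
\[
\overline\Phi(g)=\int\Phi(\gamma g)\,d\gamma,\qquad U_t(g)=\E[U(g+\sqrt t\,G)],\qquad\overline U_t(g)=\int\gamma^{-1}U_t(\gamma g)\,d\gamma,
\]
and let
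\[
\cM=\int_0^1\ip{\overline U_{1-s}(B_s)}{dB_s}.
\]
The variable $\E[N(B_T)|B_1]$ is rotation invariant, so by (\ref{trunc}) its $L^2$ distance to $\overline\Phi(B_1)$ is $\lesssim n^{d/2-1/22}$. By the Clark-Ocone formula and (\ref{hess}), $\|\overline\Phi(B_1)-\E[\overline\Phi(B_1)]-\cM\|_{L^2}\lesssim n$. Together with (\ref{noise}), this yields
\begin{equation}\label{approx}
\|N(B_T)-\E[N_n]-\cM\|_{L^2}\lesssim n^{d/2-1/22}.
\end{equation}

\subsection{Concentration of the bracket}

\begin{lemma}\label{bracket}
Let $W_t=\|\overline U_t(B_{1-t})\|^2$ and $a_t^2=1+\E[W_t]$. Uniformly in $t\in(0,1)$,
\[
\Var W_t\lesssim n^2\eta^{-3/2}a_t^2/t .
\]
\end{lemma}

\begin{proof}
Write $s=1-t$, $B_s=\sqrt sX$ and $F_0=\sqrt sX+\sqrt tG'$, where $X$, $G'$ and $\bG$ are independent standard Gaussian vectors. Let $W^{(q)}$ be the projection of $W_t$ on the $q$th chaos of $X$. It is rotation invariant.

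\emph{High orders.} The second bound in (\ref{hess}) is preserved by averaging, so w.o.p.\ it holds for $\nabla\overline U_t(B_s)$. Hence
\begin{equation}\label{high}
\sum_{q\ge1}q\,\E[(W^{(q)})^2]=\E\|DW_t\|^2\lesssim(n/\eta)^2a_t^2 .
\end{equation}

\emph{Low orders.} Fix $q\ge1$, and put $h=\overline U_t(B_s)$ and $k=DW^{(q)}/q$. Both are equivariant functions of $X$, so the average over rotations can be dropped in the following computation:
\begin{align*}
\E[(W^{(q)})^2]=\E\ip{DW_t}k&=2\sqrt s\,\E\ip h{\nabla\overline U_t(B_s)k}=2\sqrt s\,\E\ip h{\nabla U_t(B_s)k}\\
&=\frac{2\sqrt s}{\eta\sqrt t}\,\E\big[\Psi(F,F_0)\ip Gh\ip{G'}k\big].
\end{align*}
Call the last expectation $A$. In estimating it we omit errors bounded by a negligible multiple of $\|W^{(q)}\|_{L^2}$; note that $\E\|k\|^2\le\E[(W^{(q)})^2]$.

There is a second way to explore $\cD_y$. Suppose that $\bG$ is known and $F_0$ is not. Run the algorithm of Section \ref{sec2} with all the cells, where querying $Q_j$ now reveals $\Pi_iF_0$ for every $x_i\in B(x_j,2w)$. Such a query determines whether $j\in J$, as well as $\tF_J$ and $\omega_{F_0}$ on $Q_j$. This exploration thus determines $Y_y$ and $P_y$ after $|\cD_y|$ queries, each of rank $\lesssim1$. Let $P_y'$ be its projection. It is an exploration of $G'$ given $(X,\bG)$, and also an exploration of $X$ given $(G',\bG)$.

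Use (\ref{rep}), then (\ref{ibp}) for $\bG$ given $(X,G')$, and then (\ref{ibp}) for $G'$ given $(X,\bG)$. With (\ref{selfn}), we get
\begin{align*}
A&=\E\int_MY_y\ip{P_y\bG}h\ip{P_y'G'}k\,dy\\
&\lesssim\Big(\E\int_MY_y\|P_yh\|^2dy\Big)^{1/2}\Big(\E\int_MY_y\|P_y'k\|^2dy\Big)^{1/2}.
\end{align*}
By (\ref{key}), the first factor is $\lesssim\sqrt{\eta n}\,a_t$. On the event $\{2^b\le|\cD_y|<2^{b+1}\}$ we have $Y_y\lesssim2^{-b}$, and $P_y'$ is the projection of the second exploration stopped after $2^{b+1}$ queries. Lemma \ref{inv}, applied given $(G',\bG)$, shows that this event contributes $\lesssim\E[(W^{(q)})^2]/\dim\HH$ to $\E[Y_y\|P'_yk\|^2]$. There are $O(\log n)$ values of $b$, and $\vol M\asymp n\dim\HH$. So the second factor is $\lesssim\sqrt n\,\|W^{(q)}\|_{L^2}$. We conclude that, uniformly in $q$,
\begin{equation}\label{low}
\E[(W^{(q)})^2]\lesssim\frac{n^2a_t^2}{\eta t}.
\end{equation}
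The lemma follows by using (\ref{low}) for $q\le\eta^{-1/2}$ and (\ref{high}) for $q>\eta^{-1/2}$.
\end{proof}

\subsection{End of the proof}

The bracket of $\cM$ is $\langle\cM\rangle=\int_0^1W_t\,dt$. Let $\sigma^2$ be its mean. By (\ref{approx}) and Theorem \ref{thm2}, $|\sigma-\sigma_n|\lesssim n^{d/2-1/22}$ and $\sigma\sim\sigma_n$. We use the bound $a_t\le2n^{d+1}$ for $t\le n^{-2d-2}$, and the Cauchy-Schwarz inequality for larger $t$. Lemma \ref{bracket} then gives
\[
\E|\langle\cM\rangle-\sigma^2|\lesssim n\eta^{-3/4}\int_0^1a_t\,\frac{dt}{\sqrt t}\lesssim n^{31/22}\sigma_n .
\]
By the Dambis-Dubins-Schwarz theorem, $\cM=b_{\langle\cM\rangle}$ for a real Brownian motion $b$, in a filtration for which $\langle\cM\rangle$ is a stopping time. Therefore $\E[(\cM-b_{\sigma^2})^2]=\E|\langle\cM\rangle-\sigma^2|$. Since $\sigma_n\gtrsim n^{d/2}\ge n^{33/22}$,
\[
d_W\left(\frac{N_n-\E[N_n]}{\sigma_n},\mathcal N(0,1)\right)\lesssim\frac{n^{d/2-1/22}}{\sigma_n}+\Big(\frac{n^{31/22}}{\sigma_n}\Big)^{1/2}\lesssim n^{-1/22}.
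\]
It remains to take $\kappa$ small enough.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec4}

We find many saddle points at which the sign of $F$ changes $N(F)$ by exactly one. We then show that the other domains cannot compensate for this effect.

\subsection{A neck}

In polar coordinates $(r,\vartheta)$ on $\R^d$, put $R_k(r)=r^{1-d/2}J_{k+d/2-1}(r)$ and
\[
\phi=c_0R_0(r)+c_1R_1(r)\vartheta_1+c_2R_2(r)(\vartheta_1^2-1/d).
\]
This function solves $\Delta\phi=-\phi$ and belongs to the Cameron-Martin space of the Euclidean wave. Let $r_*>0$ be a zero of $R_2$. By the recurrence relations for Bessel functions, $R_0$, $R_1$ and $R_2'$ do not vanish at $r_*$. We can thus choose the coefficients so that $\phi=\vartheta_1-1$ on $\Sigma=\{r=r_*\}$ and $\nabla\phi=0$ at $p_*=r_*e_1$.

Near $p_*$, use the coordinates $s=r-r_*$ and $z=(\vartheta_2,\dots,\vartheta_d)$. By axial symmetry and the equation $\Delta\phi(p_*)=0$, the quadratic part of $\phi$ is $\frac12((d-1)s^2/r_*^2-|z|^2)$. Fix a small cylinder $\cZ=\{|s|\le a,\,|z|\le b\}$ on which $\phi$ is uniformly convex in $s$ and uniformly concave in $z$, negative for $|z|=b$, and positive at $(\pm a,0)$.

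Let $\mathcal U$ be a small ball around $\phi$ in $C^2(\{r\le r_*+1\})$. All $f\in\mathcal U$ have the same properties, are negative on $\Sigma\setminus\cZ$, and have a critical point $p(f)$ close to $p_*$. Put $v(f)=\min_s\max_zf$, the extrema being taken in $\cZ$. For $f,f+g\in\mathcal U$, uniform convexity and concavity give $v(f)=f(p(f))$ and
\begin{equation}\label{lin}
v(f+g)=v(f)+g(p(f))+O(\|g\|_{C^1}^2).
\end{equation}

\begin{lemma}\label{neck}
Let $f$ be continuous on $M$ and belong to $\mathcal U$ in a normal chart. Then $N(f)+\mathbf 1_{\{v(f)>0\}}$ is the number of components of $\{f\ne0\}\setminus\operatorname{int}\cZ$.
\end{lemma}

\begin{proof}
By concavity, every point of $\{f<0\}\cap\cZ$ is joined to the side $\{|z|=b\}$ by a segment of its slice on which $f<0$. This side is connected, since $d\ge3$. So $\{f<0\}\cap\cZ$ and $\{f<0\}\cap\partial\cZ$ are connected, and removing $\operatorname{int}\cZ$ does not change the number of negative components.

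The set $\{f>0\}\cap\partial\cZ$ consists of one convex set in each end of $\cZ$. Outside $\operatorname{int}\cZ$, these two sets are separated by $\Sigma$, where $f<0$. The slices of $\{f>0\}\cap\cZ$ are convex, and they are non-empty exactly where the convex function $s\mapsto\max_zf$ is positive. Hence $\{f>0\}\cap\cZ$ is connected if $v(f)>0$. Otherwise it has two components, one attached to each end.
\end{proof}

\subsection{Many isolated necks}

Let $m_0=w^{C_1}$, $R=w^{C_2}$ and $\e=w^{-C_3}$, where $C_1$, $C_2$, $C_3$ depend only on $d$ and are chosen large, in this order. The exponents hidden in $\lesssim$ will not depend on these three constants. We take $\kappa$ so small that $\e\ge n^{-3d}$.

Choose $cn^d$ normal charts, indexed by $\alpha$, whose centers are separated for $\varrho$ by a large constant. Let $\cZ_\alpha$ and $v_\alpha$ denote $\cZ$ and $v$ in the chart $\alpha$. Call $\alpha$ \emph{active} if:
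\begin{enumerate}
\item[(i)] in this chart, $F_0$ belongs to the ball concentric with $\mathcal U$ of half its radius, and $|v_\alpha(F_0)|\le\e$;
\item[(ii)] with $p_\alpha=p(F_0)$, every $j\in J$ such that $\varrho(x_j,p_\alpha)\le R$ satisfies $Q_j\subset\cZ_\alpha\cup(-\cZ_\alpha)$.
\end{enumerate}

Condition (i) has probability at least $c\e$. To see this, write $F_0=\xi K_{p_*}+F^\circ$, where $\xi=F_0(p_*)$ is independent of $F^\circ$. Since $\phi(p_*)=0$, the field $F^\circ$ lies in any fixed neighborhood of $\phi$ with probability bounded below. Moreover, $\xi\mapsto v(F^\circ+\xi K_{p_*})$ has slope in $[1/2,1]$ if $\cZ$ is small. So (i) holds for $\xi$ in a bounded interval of length at least $2\e$.

Suppose that (i) holds and (ii) fails. If $a_0$ is small enough, then, apart from an event of negligible probability, $|F_0|+|\nabla F_0|\le2\delta$ both at $p_\alpha$ and at a point $y$ with $c\le\varrho(y,p_\alpha)\le R+1$. The argument leading to (\ref{stable}), used with the two-point density bound, shows that this has probability $\lesssim\e^2R^d=o(\e)$. Hence the set $\mathcal A$ of active indices satisfies
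\begin{equation}\label{active}
\E|\mathcal A|\ge c\,\e n^d .
\end{equation}
W.o.p., all cells containing one of the points $\pm p_\alpha$, $\alpha\in\mathcal A$, are unstable. In particular $|\mathcal A|\le|J|\lesssim\e n^d$.

\subsection{Correlation with a test variable}

Put $\theta_\alpha=-v_\alpha(F_0)/\e\in[-1,1]$ and
\[
\Gamma=\sum_{\alpha\in\mathcal A}e^{i\ell(G(p_\alpha)-\theta_\alpha)} .
\]
Given $F_0$, Lemma \ref{osc} applies to $\Gamma$. Let $J'$ be obtained from $J$ by removing the cells contained in some $\pm\cZ_\alpha$, $\alpha\in\mathcal A$. Write $v_\alpha^+=v_\alpha$ and $v_\alpha^-(f)=v_\alpha((-1)^nf(-\,\cdot))$. For the domains of $\tF_{J'}$, set
\[
Y_y=\mu(\cD_y)^{-1}\mathbf 1_{\{1\le|S(\cD_y)|\le\mu(\cD_y)\}},
\]
with $Y_y=0$ if $\tF_{J'}(y)=0$ or the indicator vanishes.

We pass from $\tF_J$ to $\tF_{J'}$ one cylinder at a time, using Lemma \ref{neck} and Proposition \ref{top}(a). The two functions agree on $B(x_j,w)$ for $j\in J'$, so the inequality $\mu(\cD)\ge|S(\cD)|$ persists for $\tF_{J'}$. The domains with $S(\cD)=\emptyset$ are found without any query, so they do not depend on $\bG$. Hence, w.o.p.,
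\begin{equation}\label{split}
N(F)=N'-\sum_{\alpha\in\mathcal A}\sum_{\pm}\mathbf 1_{\{v_\alpha^\pm(\tF_J)>0\}}+\int_MY_y\,\mu(dy),
\end{equation}
where $N'$ depends only on $F_0$ and $0\le N'\le Cn^d$. We multiply by $\Gamma$ and apply $\E_0$. The estimates below hold w.o.p., and we omit negligible terms, such as the one coming from $N'$.

\emph{The necks.} Let $\varphi$ be the standard Gaussian density. Two integrations by parts give
\[
\E_0\big[\mathbf 1_{\{G(p_\alpha)>\theta_\alpha\}}e^{i\ell(G(p_\alpha)-\theta_\alpha)}\big]=i\varphi(\theta_\alpha)/\ell+O(\ell^{-2}).
\]
The other terms of $\Gamma$ have negligible conditional expectation given $G(p_\alpha)$. By (\ref{lin}) and Proposition \ref{top}(a), the difference $\mathbf 1_{\{v_\alpha^\pm(\tF_J)>0\}}-\mathbf 1_{\{G(p_\alpha)>\theta_\alpha\}}$ is non-zero with conditional probability $\lesssim\e$. It depends on $\lesssim1$ linear functionals of $\bG$. By Lemma \ref{osc}, its product with $\Gamma$ has conditional mean of modulus $\lesssim\sqrt\e$. So the double sum in (\ref{split}) contributes a term of modulus at least $c|\mathcal A|/\ell$.

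\emph{Small domains.} Stop the exploration of $\cD_y$ after at most $m_0$ queries, and let $S\subset J'$ be the queried set. By Proposition \ref{interp}, condition (ii) and (\ref{decay}), we have $\|P_SK_{p_\alpha}\|^2\lesssim m_0R^{1-d}$ for all $\alpha\in\mathcal A$. Thus $\Lambda=\emptyset$ in Lemma \ref{osc}, and $\E_0[Y_y\mathbf 1_{\{|S(\cD_y)|\le m_0\}}\Gamma]$ is negligible.

\emph{Large domains.} Let $r=2^bm_0$ with $b\ge0$. The variable $Y_y\mathbf 1_{\{r<|S(\cD_y)|\le2r\}}$ is at most $1/r$. It is determined by the exploration stopped after at most $2r$ queries, which has rank $\lesssim r$. By Lemma \ref{osc}, its product with $\Gamma$ has conditional mean of modulus $\lesssim r^{-1}r^{3/4}$. Summing over $b$, the integral in (\ref{split}) contributes $\lesssim\mu(M)m_0^{-1/4}\lesssim\e n^dm_0^{-1/4}$.

By the Cauchy-Schwarz inequality, we have shown that w.o.p.
\[
w^C(\e n^d)^{1/2}\Var(N(F)|F_0)^{1/2}\ge c|\mathcal A|/\ell-w^C\e n^dm_0^{-1/4}.
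\]
Take expectations and use (\ref{active}). For $C_1$ large, this gives $\sigma_n\ge\E[\Var(N(F)|F_0)^{1/2}]\gtrsim(\e n^d)^{1/2}$. Hence $\sigma_n^2\ge n^{d-(C+C_3)\kappa}$, and $\kappa$ is arbitrarily small.\qed

\section{Technical lemmas}\label{sec5}

\subsection{Proof of Lemma \ref{jets}}

(a) Put $r=\varrho(x,y)$. The rotation along a shortest geodesic from $x$ to $\pm y$ acts on $\HH$ as $e^{rA}$, where $A$ is $1/n$ times the generator of the rotations of a plane. This is a first order differential operator, and $\|A\|\le1$ on $\HH$. If $f\perp V_{x,L'}$, then $A^kf\perp V_{x,L}$ for $k\le L'-L$. Therefore
\[
\|\Pi_{y,L}f\|=\|\Pi_{x,L}e^{rA}f\|\le\sum_{k>L'-L}(er/k)^k\|f\|\le e^{-(L'-L)}\|f\|.
\]

(b) In polar coordinates around $x$, the space $\HH$ is the sum over $0\le k\le n$ of the spaces of functions $f=\psi_k(r)Y(\vartheta)$. Here $Y$ is a spherical harmonic of degree $k$ on $\mathbb S^{d-1}$, and $\psi_k$ vanishes to order exactly $k$ at $0$. These spaces are orthogonal on every ball centered at $x$, and $V_{x,L}$ is the sum of those with $k\le L$. So it suffices to prove the first inequality for such an $f$ with $k\le L$.

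The function $u=\sin(r/n)^{(d-1)/2}\psi_k$ solves
\[
u''+\lambda^2u=\frac{(k+\frac{d-1}2)(k+\frac{d-3}2)}{n^2\sin^2(r/n)}\,u,\qquad\lambda=1+\frac{d-1}{2n}.
\]
The energy $\mathcal E=(u')^2+\lambda^2u^2$ satisfies $|\mathcal E'|\le CL^2r^{-2}\mathcal E$ on $(0,\pi n/2]$. Hence, on $[L^2,\pi n/2]$, we have $\mathcal E\le C\mathcal E(L^2)\le C\int_{L^2}^{L^2+1}u^2$. By parity, $\int_Mf^2\le Cn\int_{B(x,2L^2)}f^2$, as required.

By duality, every unit vector of $V_{x,L}$ can be written as $\int_{B(x,2L^2)}\zeta(z)K_z\,dz$ with $\|\zeta\|_{L^2}\le C$, so that $\|\zeta\|_{L^1}\le CL^d$. The second inequality follows from (\ref{decay}) if $\varrho(x,y)\ge8L^2$, and it is trivial otherwise.\qed

\subsection{Proof of Proposition \ref{samp}}

Let $J^\circ=\{j\in J^*:\|\Pi_jF_0\|\le\ell^d\}$. W.o.p., $J^\circ=J^*$. We use Yomdin's quantitative Sard theorem \cite{Yo}: if $k\geq2$, $\|f\|_{C^k}\le A$ on a fixed ball of $\R^d$ and $0<\beta\le A$, then $f(\{|\nabla f|\le\beta\})$ is covered by $C_k(A/\beta)^{d/k}$ intervals of length $\beta$.

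For $g\in V_j$ orthogonal to $K_{x_j}$, let
\[
\Xi_j(g)=\{t\in\R:\|g+tK_{x_j}\|\le\ell^d,\ s_j(g+tK_{x_j})\le2\delta\}.
\]
If $t\in\Xi_j(g)$, then $f=-g/K_{x_j}$ satisfies $\|f\|_{C^k(Q_j)}\le C_k\ell^d$, and $|t-f|+|\nabla f|\le C\delta$ at some point of $Q_j$. Since $k$ is arbitrary and $\e\ge n^{-3d}$, the set $\Xi_j(g)$ has measure at most $p$, for a deterministic $p=\e n^{o(1)}$.

Call a set $T$ of indices \emph{$\lambda$-free} if $\|\sum_{j\in T}u_j\|^2\ge\lambda\sum_{j\in T}\|u_j\|^2$ for all $u_j\in V_j$. This means that the covariance of $(\Pi_jF_0)_{j\in T}$ is at least $\lambda I$. In law, this family is then the sum of $(\sqrt\lambda\,\zeta_jK_{x_j})_{j\in T}$, with independent standard Gaussian $\zeta_j$, and of an independent remainder. Conditioning on the remainder, we get
\begin{equation}\label{free}
\PP(T\subset J^\circ)\le(p/\sqrt\lambda)^{|T|}.
\end{equation}
Put $r_0=\ell^{2d+1}$. From now on, the distance between two indices $i,j$ means $\varrho(x_i,x_j)$. By Lemma \ref{jets}(b), for each fixed $k$ and large $n$, every $r_0$-separated set of at most $k$ indices is $\frac12$-free.

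\begin{lemma}\label{dom}
Let $\beta>0$, and let $A_j$ be deterministic non-negative symmetric matrices of size at most $\dim\HH$, with $\|A_j\|\le1$. Then, w.o.p., $\|\sum_{j\in J^\circ}A_j\|\le n^\beta(1+\e\|\sum_jA_j\|)$.
\end{lemma}

\begin{proof}
The indices can be split into $Cr_0^d$ classes that are $r_0$-separated, so we may consider a single class. Enlarge $\Xi_j(g)$, measurably in $g$, to a set of period $1/\ell$ and density exactly $\ell p$. Let $\xi_j$ be the indicator that $F_0(x_j)$ belongs to this set, where $g=\Pi_jF_0-F_0(x_j)K_{x_j}$. Then $\xi_j\ge\mathbf 1_{\{j\in J^\circ\}}$.

By Poisson summation, the density of $\zeta_j/\sqrt2$ modulo $1/\ell$ is uniform up to a factor $1+O(e^{-\ell^2})$. Fix $k$. The decomposition preceding (\ref{free}) shows that $\E\prod_{j\in T}\xi_j-(\ell p)^{|T|}$ is negligible for $|T|\le k$. So, up to a negligible error, $\E\tr(\sum\xi_jA_j)^k$ is the same as for independent Bernoulli variables of mean $\ell p$.

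For independent variables, the matrix Chernoff inequality \cite{Tr} gives $\|\sum\xi_jA_j\|\le6\ell p\|\sum A_j\|+\ell$ except with probability $2^{-\ell}\dim\HH$. We conclude by Markov's inequality, taking $k$ arbitrarily large.
\end{proof}

Proposition \ref{samp} follows by taking first $A_j=1$, and then $A_j$ equal to $cw^{-d}$ times the matrix of the quadratic form $\|h\|_j^2$. In the second case $\|\sum_jA_j\|\le Cn$.\qed

\subsection{Proof of Proposition \ref{interp}}

Fix $A>0$. We prove the statement with probability $1-O(n^{-A})$. In this proof, constants may depend on $A$ and $\kappa$. Put $m_*=\e^{1-d}w^{-2d}$.

\medskip\noindent\emph{Step 1: clumps.}
Let $k_0$ be a large constant. By (\ref{free}), outside an event of probability $Cn^d(Cw^dp)^{k_0}\le n^{-A}$, no index has $k_0$ elements of $J^\circ$ within distance $w$ that are $r_0$-separated. We assume this, and also that $J\subset J^\circ$. By Lemma \ref{dom}, we may further assume that, for all $L=2^bw$ with $b\geq0$, at most $w^{1/2}(1+\e L^d)$ elements of $J$ lie within distance $L$ of any index. Now $\min(m_*,\e L^d)\le w^{-2}L^{d-1}$ and $1\le w^{-2}L^{d-1}$. So every $S\subset J$ with $|S|\le m_*$ satisfies, for these $L$ and all $j$,
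\begin{equation}\label{sparse}
\#\{i\in S:\varrho(x_i,x_j)\le L\}\le L^{d-1}/w .
\end{equation}

Put $r_{a+1}=r_a^{2d+1}$. Start with a maximal $r_0$-separated subset $\mathcal C$ of $J$, and give each of its elements the rank $a(i)=0$. Whenever two elements $i,i'$ with $a(i)\ge a(i')$ are within distance $r_{a(i)+1}/2$, delete $i'$ and increase $a(i)$ by one. At all times, every element of $J$ is within distance $r_{a(i)}$ of some $i\in\mathcal C$. An element of rank $a$ has $a+1$ of the initial elements within distance $r_a$. Since $r_{k_0}$ is a power of $\ell$, it is less than $w$, and the ranks stay below $k_0$.

When the process stops, put $E_i=V_{x_i,9r_{a(i)}}\supset V_i$ for $i\in\mathcal C$. By Lemma \ref{jets}(b), the cosine of the angle between two distinct spaces $E_i$ is $o(1)$, uniformly.

\medskip\noindent\emph{Step 2: reduction.}
We will show that, apart from an event of negligible probability,
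\begin{equation}\label{riesz}
\Big\|\sum_{i\in T}u_i\Big\|^2\ge\frac1w\sum_{i\in T}\|u_i\|^2\qquad\mbox{for all }T\subset\mathcal C\mbox{ with }|T|\le m_*\mbox{ and all }u_i\in E_i .
\end{equation}
This implies the proposition. Indeed, assign to each $j\in S$ some $i\in\mathcal C$ within distance $r_{a(i)}$, and let $T$ be the set obtained. Let $h'$ be the projection of $h$ on $\sum_{i\in T}E_i$. By (\ref{riesz}) and Lemma \ref{jets}(b), $\|h'\|^2\le Cw\sum_{j\in S}\|h\|_j^2$. By Lemma \ref{jets}(a), $\|\Pi_j(h-h')\|\le\nu^2\|h\|$ for $j\in S$. The vector with component $h-h'$ in $\HH$ and components $-\nu^{-1}\Pi_j(h-h')$ in $V_j$, $j\in S$, lies in the kernel of $P_S$. Hence $\|P_Sh\|\le\|h'\|+\nu|S|^{1/2}\|h\|$, which is enough.

\medskip\noindent\emph{Step 3: a counterexample has a short description.}
Suppose that (\ref{riesz}) fails, and take a minimal set $T$ for which it does. Normalize so that $\sum_{i\in T}\|u_i\|^2=1$ and $u=\sum_{i\in T}u_i$ satisfies $\|u\|^2<1/w$. Since $\sum_{k\le|T|}1/k<\ell$, there is $k\ge1$ such that at least $k$ of the $u_i$ have norm at least $\tau=(k\ell)^{-1/2}$.

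Let $\Pi_j^+=\Pi_{x_j,9r_{k_0}}$, which has rank $n^{o(1)}$. For every index $j$, put
\begin{equation}\label{array}
v_j=\sum_{i\in T:\,\varrho(x_i,x_j)\le w}\Pi_j^+u_i=\Pi_j^+u-\sum_{L=2^bw}\ \sum_{i\in T:\,L<\varrho(x_i,x_j)\le2L}\Pi_j^+u_i .
\end{equation}
We measure arrays $(v_j)$ in the norm $\max_j\|v_j\|$. We claim that $(v_j)$ lies within $\tau/8$ of a deterministic family of at most $e^k$ arrays.

For the first term in (\ref{array}), we use the dual Sudakov inequality \cite{PT}. It states that, for any seminorm $\|\cdot\|_*$, the unit ball of $\HH$ is covered by $\exp(C(\E\|G\|_*/t)^2)$ balls of radius $t$ for $\|\cdot\|_*$. We have $\E\max_j\|\Pi_j^+G\|\le n^{o(1)}$ and $\|u\|^2<1/w$. So $(\Pi_j^+u)_j$ is within $\tau/16$ of one of $\exp(n^{o(1)}k/w)$ fixed arrays.

For the second term, fix $L$ and partition the indices into the Voronoi tiles of a maximal $L$-separated set. For a tile $\mathcal B$, put
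\[
c_{\mathcal B}^2=\sum_{i\in T\cap\mathcal B}\|u_i\|^2,\qquad s_{\mathcal B}=\sum_{i\in T\cap\mathcal B}\|u_i\|\le(L^{d-1}/w)^{1/2}c_{\mathcal B},
\]
where we used (\ref{sparse}). Call an array \emph{elementary} if it has the form $(\mathbf 1_{\{L<\varrho(x_i,x_j)\le2L\}}\Pi_j^+u')_j$ with $u'$ in the range of $\Pi_i^+$. The contribution of $\mathcal B$ is a convex combination of the elementary arrays with $u'=s_{\mathcal B}u_i/\|u_i\|$. By Lemma \ref{jets}(b), each of them has norm at most $b_{\mathcal B}=n^{o(1)}w^{-1/2}c_{\mathcal B}$.

If $b_{\mathcal B}\le\tau/\ell$, replace this contribution by zero. Otherwise, sample $\lceil\ell^3b_{\mathcal B}^2/\tau^2\rceil$ terms independently from the convex combination. By Hoeffding's inequality in Hilbert space and a union bound over $j$, with positive probability their average is within $\tau/\ell$ of the contribution. Each $j$ is affected by $O(\log n)$ pairs $(L,\mathcal B)$, so the total error is $o(\tau)$.

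Since $\sum_{\mathcal B}c_{\mathcal B}^2=1$ for each $L$, we have used at most $n^{o(1)}k/w$ elementary arrays. After rounding $u'$ to precision $n^{-3d}$, there are $\exp(n^{o(1)})$ choices for each. This proves the claim. The same estimates show that
\begin{equation}\label{vsmall}
\max_j\|v_j\|\le n^{o(1)}w^{-1/2}.
\end{equation}

\medskip\noindent\emph{Step 4: union bound.}
Fewer than $k_0$ elements of $\mathcal C$ lie within distance $w$ of any index. By the angle bound of Step 1, each $i\in T$ satisfies $\|v_i\|\ge\|u_i\|/2$, unless some $i'\in T$ within distance $w$ has $\|u_{i'}\|\ge2\|u_i\|$. Iterating, every $i$ with $\|u_i\|\ge\tau$ is within distance $\ell w$ of an index $j$ with $\|v_j\|\ge\tau/2$. In particular, (\ref{vsmall}) forces $k\ge\sqrt w$.

Let $(\bar v_j)$ be the approximating array. Let $\mathcal K$ be the set of indices within distance $\ell w$ of $\{j:\|\bar v_j\|\ge3\tau/8\}$. Then $\mathcal K$ contains $k$ elements of $T$. If $\|\bar v_j\|\ge3\tau/8$, then $\|v_j\|\ge\tau/4$, so $j$ is within distance $w$ of some $i\in T$ with $\|u_i\|\ge\tau/(4k_0)$. There are at most $Ck\ell$ such $i$, and therefore $|\mathcal K|\le n^{o(1)}kw^d$.

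By minimality, every proper subset of $T$ is $1/w$-free. Thus one of at most $e^k$ deterministic sets, of size at most $n^{o(1)}kw^d$, contains a $1/w$-free set of $k-1$ elements of $J^\circ$. By (\ref{free}), the probability that this happens for some $k\geq\sqrt w$ is at most
\[
\sum_{k\ge\sqrt w}e^k\big(n^{o(1)}w^d\big)^{k-1}(p\sqrt w)^{k-1}.
\]
This is negligible, because $p\le n^{o(1)}w^{-2d}$.\qed

\subsection{Proof of Proposition \ref{top}}

By Lemma \ref{jets}(a) and interior estimates, $\|h-\Pi_jh\|_{C^2(Q_j)}\le Ce^{-\ell}\|h\|$. W.o.p., the norms of $F_0$, $G$ and all the $Z_j$ are at most $n^d$, and $\|F_0\|_{C^2},\|G\|_{C^2}\le\log n$. This gives (a).

For (b), we may assume by (\ref{stable}) that $|F|+|\nabla F|\ge e^{-\ell/4}$ on $M$. Let $x$ be a zero of $f_t=F+t(\tF_J-F)$, with $t\in[0,1]$. If $x$ belongs to a cell that is not unstable, then $|\nabla f_t(x)|\ge\delta/2$ and $|\partial_tf_t(x)|\le C\e\log n$. Otherwise, $|\nabla f_t(x)|\ge\frac12e^{-\ell/4}$ and $|\partial_tf_t(x)|\le e^{-\ell/2}$. In both cases $|F_0(x)|<\delta/4$. Cut off the vector field $-\partial_tf_t\,\nabla f_t/|\nabla f_t|^2$ outside a small neighborhood of $\{(t,x):f_t(x)=0\}$. Its flow gives the homeomorphism in (b), and moves every point by at most $1$.

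It is now enough to prove that, w.o.p., for every $x$ with $F(x)\ne0$, the component $\cD'$ of $x$ in $\{F\ne0\}\cap B(x,4\ell)$ contains a point where $|F|>1/w$. Indeed, $|F_0|\ge3\delta$ on the ball of radius $w^{-2}$ around such a point, and this ball is fixed by the homeomorphism.

The function $u=|F|\mathbf 1_{\cD'}$ satisfies $\Delta u+2u\ge0$ weakly in $B(x,4\ell)$. So $u(z)\le C_0\int_{B(z,1)}u$ for the unit balls contained in $B(x,4\ell)$. Put $c_0=1/(2C_0)$. We claim that, w.o.p.,
\begin{equation}\label{volume}
\vol\big(B(x_j,2)\cap\{|F|\le1/w\}\big)\le c_0\quad\mbox{for all }j .
\end{equation}
Fix $k$. By convergence to the Euclidean wave, the density of $(F(z_1),\dots,F(z_k))$ is bounded by $C_k$ outside a subset of $B(x_j,2)^k$ of measure $c_0^k/2$. If (\ref{volume}) fails for $j$, then $\max_i|F(z_i)|\le1/w$ on a set of the remaining $k$-tuples of measure at least $c_0^k/2$. By Markov's inequality, this has probability at most $C_k'w^{-k}$. The claim follows, since $k$ is arbitrary.

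Moving a short distance from $x$ in the direction in which $|F|$ increases, we find $z\in\cD'$ with $u(z)\ge e^{-\ell}$. If $u\le1/w$ everywhere, the mean value inequality and (\ref{volume}) give a point within distance $1$ of $z$ at which $u\ge2u(z)$. Repeating this $2\ell$ times leads to a contradiction, and (c) is proved.\qed

\begin{thebibliography}{99}\small

\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman (1987): Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. {\it Comm. Math. Phys.} {\bf 111}, pp. 505-531.

\bibitem{BMM22} D. Beliaev, M. McAuley and S. Muirhead (2022): Fluctuations of the number of excursion sets of planar Gaussian fields. {\it Probab. Math. Phys.} {\bf 3}, pp. 105-144.

\bibitem{BMM23} D. Beliaev, M. McAuley and S. Muirhead (2023): A covariance formula for the number of excursion set components of Gaussian fields and applications. arXiv:2303.07823.

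\bibitem{BMM24} D. Beliaev, M. McAuley and S. Muirhead (2024): A central limit theorem for the number of excursion set components of Gaussian fields. {\it Ann. Probab.} {\bf 52}, pp. 882-922.

\bibitem{BH} S. Ben Hariz (2026): A functional Breuer-Major theorem under finite variance, with application to the $R/S$ test for long memory. arXiv:2611.26793.

\bibitem{BS} E. Bogomolny and C. Schmit (2002): Percolation model for nodal domains of chaotic wave functions. {\it Phys. Rev. Lett.} {\bf 88}, 114102.

\bibitem{BM} P. Breuer and P. Major (1983): Central limit theorems for non-linear functionals of Gaussian fields. {\it J. Mult. Anal.} {\bf 13}, pp. 425-441.

\bibitem{CNN} S. Campese, I. Nourdin and D. Nualart (2020): Continuous Breuer-Major theorem: tightness and nonstationarity. {\it Ann. Probab.} {\bf 48}, pp. 147-177.

\bibitem{Gr} F. Grotto (2026): The missing central limit theorems for local functionals of Berry's random wave model. arXiv:2606.06489.

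\bibitem{MPZ} P. Mansanarez, G. Poly and G. Zheng (2026): Breuer-Major-Donsker invariance principle. arXiv:2607.11469.

\bibitem{MR} D. Marinucci and M. Rossi (2015): Stein-Malliavin approximations for nonlinear functionals of random eigenfunctions on $\mathbb S^d$. {\it J. Funct. Anal.} {\bf 268}, pp. 2379-2420.

\bibitem{MRW} D. Marinucci, M. Rossi and I. Wigman (2020): The asymptotic equivalence of the sample trispectrum and the nodal length for random spherical harmonics. {\it Ann. Inst. H. Poincar\'e Probab. Stat.} {\bf 56}, pp. 374-390.

\bibitem{Mc} M. McAuley (2026): Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association. arXiv:2601.04002.

\bibitem{MM} M. McAuley and S. Muirhead (2025): Limit theorems for the number of sign and level-set clusters of the Gaussian free field. Preprint.

\bibitem{MZ} D. Milesis and G. Zheng (2026): $L^p$ maximal inequalities for Gaussian subordination with applications to Breuer-Major-Donsker principles. arXiv:2610.09404.

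\bibitem{NS09} F. Nazarov and M. Sodin (2009): On the number of nodal domains of random spherical harmonics. {\it Amer. J. Math.} {\bf 131}, pp. 1337-1357.

\bibitem{NS16} F. Nazarov and M. Sodin (2016): Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions. {\it J. Math. Phys. Anal. Geom.} {\bf 12}, pp. 205-278.

\bibitem{NS20} F. Nazarov and M. Sodin (2020): Fluctuations in the number of nodal domains. {\it J. Math. Phys.} {\bf 61}, no. 12.

\bibitem{NN} I. Nourdin and D. Nualart (2020): The functional Breuer-Major theorem. {\it Probab. Theory Related Fields} {\bf 176}, pp. 203-218.

\bibitem{NP} I. Nourdin and G. Peccati (2012): {\it Normal approximations with Malliavin calculus}. Cambridge University Press.

\bibitem{NPR} I. Nourdin, G. Peccati and M. Rossi (2019): Nodal statistics of planar random waves. {\it Comm. Math. Phys.} {\bf 369}, pp. 99-151.

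\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio (2005): Every decision tree has an influential variable. {\it Proc. 46th IEEE FOCS}, pp. 31-39.

\bibitem{PT} A. Pajor and N. Tomczak-Jaegermann (1986): Subspaces of small codimension of finite-dimensional Banach spaces. {\it Proc. Amer. Math. Soc.} {\bf 97}, pp. 637-642.

\bibitem{RV} M. Rudelson and R. Vershynin (2008): On sparse reconstruction from Fourier and Gaussian measurements. {\it Comm. Pure Appl. Math.} {\bf 61}, pp. 1025-1045.

\bibitem{SS} O. Schramm and J. E. Steif (2010): Quantitative noise sensitivity and exceptional times for percolation. {\it Ann. of Math.} {\bf 171}, pp. 619-672.

\bibitem{Sz} G. Szeg\H{o} (1975): {\it Orthogonal polynomials}. 4th edition. American Mathematical Society.

\bibitem{Tr} J. A. Tropp (2012): User-friendly tail bounds for sums of random matrices. {\it Found. Comput. Math.} {\bf 12}, pp. 389-434.

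\bibitem{Yo} Y. Yomdin (1983): The geometry of critical and near-critical values of differentiable mappings. {\it Math. Ann.} {\bf 264}, pp. 495-515.

\end{thebibliography}
\end{document}
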